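\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal W}

\begin{document}

\title[Orbit counting in solution sets]{Orbit counting in solution sets of equations for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we count the solutions of an arbitrary system of equations over a torsion-free hyperbolic group, where any of the unknowns may be existentially quantified. Solutions are ordered by displacement in a geometric action with volume entropy $h$. We show that the number with displacement at most $T$ either is at most quasi-polynomial or has order $T^{d-1}e^{hT/m}$, for positive integers $m$ and $d$ depending only on the solution set. For CAT$(-1)$ spaces satisfying an irrationality condition we obtain an asymptotic, and a corresponding one for closed geodesics. Counting in a conjugacy class is the case $m=2$, $d=1$.
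\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a proper geodesic Gromov hyperbolic space and let $\Gamma$ be a non-elementary torsion-free group acting on $X$ by isometries, properly and cocompactly. For example, $\Gamma$ may be the fundamental group of a finite metric graph, or of a closed negatively curved manifold, acting on the universal cover. Convex cocompact groups are included, by passing to a neighbourhood of the convex hull of the limit set. For our sharpest results we will also assume:
\begin{itemize}
\item[(H)] $X$ is CAT$(-1)$ and the translation lengths $\ell(g)$, $g\in\Gamma$, do not all lie in a discrete subgroup of $\mathbb R$.
\end{itemize}
After rescaling, this always holds for closed negatively curved manifolds.

Fix $o\in X$ and write $|g|=d_X(o,go)$. Coornaert \cite{Co} showed that
\[
\#\{g\in\Gamma\colon |g|\le T\}\asymp e^{hT},
\]
where $h>0$ is the volume entropy. Here $\asymp$ means that the ratio of the two sides stays between two positive constants for large $T$, and $\sim$ will mean that it tends to $1$.

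A non-trivial conjugacy class grows like $e^{hT/2}$. It is the set of $x$ for which a particular equation, $x=ygy^{-1}$, has a solution $y$, and it is natural to ask what happens for other equations. Consider a set
\[
\{x\in\Gamma^n\colon s_1(x,y)=\dots=s_q(x,y)=1\text{ for some }y\in\Gamma^k\},
\]
where the $s_i$ are words in the unknowns and in elements of $\Gamma$, and $k\ge0$. A finite union of such sets is called \emph{Diophantine}. We call a finite Boolean combination of Diophantine sets \emph{constructible}. For $x\in\Gamma^n$ and $D\subset\Gamma^n$ put
\[
L(x)=|x_1|+\dots+|x_n|,\qquad N_D(T)=\#\{x\in D\colon L(x)\le T\}.
\]
Our main result describes this function for every constructible set.

\begin{theorem}\label{thm:main}
Let $D\subset\Gamma^n$ be constructible. Then either $N_D(T)=O(e^{C(\log T)^2})$ for some $C>0$, or there are integers $m,d\ge1$, depending on $D$ but not on the action, such that
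\[
N_D(T)\asymp T^{d-1}e^{hT/m}.
\]
In the second case, if \textup{(H)} holds then there is $C>0$ such that
\[
N_D(T)\sim C\,T^{d-1}e^{hT/m},\quad\text{as }T\to\infty.
\]
\end{theorem}

The integers have an algebraic meaning, given in section 3: $m$ is the least number of times that a free parameter can appear in a parametric family of elements of $D$, and $d$ is the largest number of independent parameters that can appear exactly $m$ times. Every pair $(m,d)$ occurs, as one sees by listing each coordinate of $\Gamma^d$ $m$ times. The theorem counts, for instance, the homomorphisms to $\Gamma$ from any finitely presented group. It also shows that the exponent $h/2$ is common to a large class of sets.

\begin{corollary}\label{cor:half}
Let $D\ne\Gamma$ be a Diophantine subset of $\Gamma$ which is invariant under conjugation and contains a non-trivial element. Then $m=2$, so that $N_D(T)\sim CT^{d-1}e^{hT/2}$ under \textup{(H)}. This applies to the set of values of any non-trivial word, and to any finite product of non-trivial conjugacy classes, unless that set is all of $\Gamma$.
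\end{corollary}

We can also count closed geodesics. If $D\subset\Gamma$ is invariant under conjugation, let $\pi_D(T)$ be the number of non-trivial conjugacy classes in $D$ of translation length at most $T$.

\begin{theorem}\label{thm:closed}
Assume \textup{(H)} and let $D\subset\Gamma$ be constructible and invariant under conjugation. Then either $\pi_D(T)=O(e^{C(\log T)^2})$ for some $C>0$, or there are integers $m^\circ,d^\circ\ge1$, depending only on $D$, and $C>0$ such that
\[
\pi_D(T)\sim C\,T^{d^\circ-2}e^{hT/m^\circ},\quad\text{as }T\to\infty.
\]
\end{theorem}

Torsion has to be excluded, because the centralizer of a finite order element is a Diophantine set whose growth rate need not have the form $h/m$. We do not obtain error terms. We also do not decide whether the first alternative can be improved to a polynomial bound, or whether the theorems extend to all first-order definable sets.

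For a conjugacy class, the asymptotic in Theorem \ref{thm:main} goes back to Huber \cite{Hu}, who treated cocompact Fuchsian groups. Douma \cite{Do} considered regular trees and Parkkonen and Paulin \cite{PP} negatively curved manifolds. Metric trees were treated by Kenison and Sharp \cite{KS}, whose paper is our starting point, and by Broise-Alamichel, Parkkonen and Paulin \cite{BPP}. Recently Baumgartner and Pollicott \cite{BP} have covered convex cocompact actions on CAT$(-1)$ spaces.

Certain quadratic equations have also been studied. Park \cite{Pa} counted conjugacy classes of commutators in free groups. Erlandsson and Souto \cite{ES} showed that the number of closed geodesics of commutator length $g$ on a closed hyperbolic surface is asymptotic to $CT^{6g-4}e^{T/2}$, with $C$ explicit. This is an instance of Theorem \ref{thm:closed}, as is the prime geodesic theorem. Very recently, Chakraborty, Choi and Nag \cite{CCN} have studied the number of elements and conjugacy classes of fixed genus in hyperbolic groups.

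For general systems the results we know of are qualitative. Solution sets are EDT0L languages \cite{CDE,CE}. Kharlampovich and Myasnikov \cite{KM} proved, as proposed by Bestvina and Feighn, that a definable subset of a free group or its complement consists of words which are mostly covered by repeated pieces. This already explains the gap between $h$ and $h/2$ for subsets of a free group. We are not aware of an earlier determination of the growth rate for a general system, even over a free group with its word metric.

The arguments in \cite{KS,Pa,ES} begin with an explicit description of all the solutions. We do without one. Instead we combine the canonical representatives of Rips and Sela \cite{RS} with a compression argument of Plandowski and Rytter \cite{PR}, and show that all but a small proportion of the solutions belong to finitely many parametric families. These are counted using Roblin's equidistribution theorem \cite{Ro}. The next section collects the results we quote. Section 3 defines $m$ and $d$ and proves the upper bound. Section 4 determines how two families can overlap and proves the lower bound. The asymptotic is obtained in section 5, and section 6 deals with closed geodesics.

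\section{Preliminaries}

We refer to \cite{BH,GH} for hyperbolic spaces and groups. We write $(g|g')=\frac12(|g|+|g'|-|g^{-1}g'|)$ for the Gromov product at $o$, and choose a geodesic $[o,go]$ for each $g$. By cocompactness, cutting $[o,go]$ into subsegments factorizes $g$ into elements whose lengths are those of the subsegments, each up to a bounded error.

For $r\ge1$, Coornaert's estimate gives
\begin{equation}\label{eq:V}
V_r(t):=\#\{u\in\Gamma^r\colon L(u)\le t\}\asymp(1+t)^{r-1}e^{ht},\qquad t\ge0.
\end{equation}
We call $A\subset\Gamma^r$ \emph{thin} if $N_A(t)=o(V_r(t))$.

Non-trivial elements of $\Gamma$ have cyclic centralizers, and their stable translation lengths are bounded away from zero. Hence, uniformly in $g\ne1$ and $g'$,
\begin{equation}\label{eq:cent}
\#\{k\in\Gamma\colon |k|\le t,\ k^{-1}gk=g'\}=O(1+t).
\end{equation}

Fix a finite generating set $S$ of $\Gamma$ and let $F$ be the free group on $S$. A word in $S^{\pm1}$ is a \emph{$\lambda$-quasi-geodesic} if each subword, with $k$ letters say, represents an element of length at least $k/\lambda-\lambda$. By the Morse lemma there is $C_0=C_0(\lambda)$ with the following property. If such a word is divided into consecutive subwords representing $g_0,\dots,g_q$, then
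\begin{equation}\label{eq:morse}
|g_0\cdots g_q|\ge|g_0|+\dots+|g_q|-qC_0.
\end{equation}

\begin{theorem}[Rips--Sela]\label{thm:RS}
For each Diophantine set $E\subset\Gamma^n$ there are $\lambda\ge1$ and a Diophantine set $\widetilde E\subset F^n$ whose image in $\Gamma^n$ is $E$, such that every $x\in E$ has a lift $\tilde x\in\widetilde E$ whose coordinates, as reduced words, are $\lambda$-quasi-geodesics.
\end{theorem}

This is the reduction in \cite[Section 4]{RS}; for the quasi-geodesic property see also \cite[Section 3]{Da} and \cite{CE}. In brief, one rewrites the system using triangular equations $g_1g_2g_3=1$. The canonical representatives of a solution are uniform quasi-geodesics, and in each triangle they have the form $y_ic_iy_{i+1}^{-1}$ in $F$, where the $c_i$ have bounded length and $c_1c_2c_3=1$ in $\Gamma$. The finitely many choices of the $c_i$, and of representatives for the constants, give the systems defining $\widetilde E$. If $\Gamma=F$, one simply takes $\widetilde E=E$.

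The next lemma is known in the theory of data compression (cf.\ \cite{RRRS}).

\begin{lemma}\label{lem:LZ}
Fix a finite alphabet and $B>0$. For $t\ge2$, there are at most $e^{O((\log t)^2)}$ words of length at most $t$ which have at most $Bk$ distinct subwords of length $k$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Divide such a word, from left to right, into phrases. Each phrase is the shortest string starting at the current position which has no occurrence starting earlier; the last phrase may be incomplete. A window which contains a complete phrase is the first occurrence of its contents, so at most $4Bk$ windows of length $4k$ do so.

Consider the phrases with length in $[k,2k)$. Apart from at most eight near the ends of the word, each lies in at least $2k$ windows of length $4k$, and each window contains at most four of them. So there are at most $8B+8$, and there are $O(\log t)$ phrases in all. Given what precedes it, a phrase is determined by its length, its last letter, and the start of an earlier occurrence of its other letters.
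\end{proof}

Under (H), the Gromov product extends to a continuous function $\overline X\times\overline X\to[0,\infty]$, where $\overline X=X\cup\partial X$. For $u\in\Gamma^k$ let $\xi(u)\in\overline X^{2k}$ be the tuple of points $u_j^{\pm1}o$.

\begin{lemma}\label{lem:equi}
Assume \textup{(H)} and let $k,m\ge1$. There is a finite measure $\nu_k$ on $(\partial X)^{2k}$ such that, for all continuous $f,\Phi\colon\overline X^{2k}\to\mathbb R$,
\[
\lim_{T\to\infty}\frac{1}{T^{k-1}e^{hT/m}}\sum_{mL(u)+\Phi(\xi(u))\le T}f(\xi(u))=m^{1-k}\int fe^{-h\Phi/m}\,d\nu_k.
\]
\end{lemma}

\begin{proof}
Roblin's theorem \cite[Th\'eor\`eme 4.1.1]{Ro} states that $e^{-ht}\sum_{|g|\le t}\delta_{(go,g^{-1}o)}$ converges weakly to a finite non-zero measure $\nu_1$ on $(\partial X)^2$. If increasing functions satisfy $A(t)\sim at^je^{ht}$ and $B(t)\sim be^{ht}$, then $\int A(t-s)\,dB(s)\sim abh\,t^{j+1}e^{ht}/(j+1)$. This proves the lemma, with $\nu_k=h^{k-1}\nu_1^{\otimes k}/(k-1)!$, when $\Phi$ is constant and $f$ is a product of positive functions of the pairs $(u_jo,u_j^{-1}o)$. The Stone--Weierstrass theorem gives general $f$. A partition of unity subordinate to sets on which $\Phi$ is almost constant gives general $\Phi$.
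\end{proof}

\section{Families, Weights and Decompositions}

Let $\Gamma_r$ be the free product of $\Gamma$ with the free group on \emph{parameters} $z_1,\dots,z_r$. A \emph{family} is an element $w\in\Gamma_r^n$, for some $r\ge0$. Substituting $u\in\Gamma^r$ for the parameters gives $w(u)\in\Gamma^n$. For a symbol $\tau=z_j^{\pm1}$ we write $u_\tau=u_j^{\pm1}$.

Each coordinate of $w$ has a unique normal form
\begin{equation}\label{eq:nf}
c_0\tau_1c_1\cdots\tau_qc_q,
\end{equation}
with $c_i\in\Gamma$, and $c_i\ne1$ whenever $\tau_{i+1}=\tau_i^{-1}$. The \emph{weight}of $z_j$ is the total number of appearances of $z_j^{\pm1}$ in the coordinates of $w$. We write $\|w\|$ for the sum of the lengths $|c_i|$ of all the coefficients.

Diophantine sets are closed under finite unions and intersections, and under taking preimages by the maps $u\mapsto w(u)$. We may therefore write our constructible set as a finite union
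\[
D=\bigcup_i\,(E_i\setminus E_i'),
\]
with $E_i$ and $E_i'$ Diophantine.

\begin{definition}
A family $w$ \emph{lies in $D$} if, for some $i$, we have $w(u)\in E_i$ for every $u$ and $w(u)\notin E_i'$ for at least one $u$. We let $m$ be the least positive weight of a parameter in a family lying in $D$, with $m=\infty$ if there is none.
\end{definition}

Suppose $m<\infty$ and $w$ lies in $D$. Call a parameter \emph{light} if it has weight $m$ and \emph{heavy} if it has larger weight. Let $\Lambda$ be the subgroup generated by $\Gamma$ and the heavy parameters. Each coordinate of $w$ also has a normal form \eqref{eq:nf} in which the $\tau_i$ are light and the $c_i$ belong to $\Lambda$. An \emph{occurrence} of a light symbol $\tau$ is an appearance of $\tau$ in this normal form of some $w_i$ or $w_i^{-1}$, so $\tau$ has exactly $m$ occurrences. The \emph{continuation} of an occurrence is the pair $(c,\tau')$ formed by the next coefficient and the next light symbol, if there is one.

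\begin{definition}
The family $w$ is \emph{reducible} if, for some light $\tau$, all $m$ occurrences of $\tau$ have continuations and these are equal. We let $d$ be the supremum of the number of light parameters in an irreducible family lying in $D$.
\end{definition}

Suppose that $(c,\tau')$ is such a common continuation. Then $\tau'\ne\tau$, since words are finite. Also $\tau'\ne\tau^{-1}$, since otherwise reading backwards gives $c=c^{-1}$, and so $c=1$. Thus $w$ contains $m$ disjoint subwords $(\tau c\tau')^{\pm1}$, which use up all appearances of both parameters. We \emph{merge} the two parameters by replacing $\tau c\tau'$ with $\tau$. This is an invertible change of variables, so the new family has the same image and lies in $D$. Fewer parameters appear in it, and $\tau$ is still light. In particular, $d\ge1$.

The following lemma produces families. Its proof adapts the argument used by Plandowski and Rytter \cite{PR} for shortest solutions of word equations.

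\begin{lemma}\label{lem:model}
Let $\widetilde E\subset F^n$ be Diophantine. There are constants $r_0$ and $B$ with the following property. For each $\tilde x\in\widetilde E$ there are $r\le r_0$, an $n$-tuple $W$ of words in $S^{\pm1}\cup\{z_1,\dots,z_r\}^{\pm1}$, and non-empty words $v_1,\dots,v_r$ in $S^{\pm1}$, such that
\begin{enumerate}
\item substituting $v_j$ for $z_j$ in $W$ gives the reduced words of $\tilde x$, letter for letter;
\item $W(u)\in\widetilde E$ for all $u\in F^r$;
\item each coordinate of $W$ has at most $Bk$ distinct subwords of length $k$, for all $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one system. After adding unknowns, its equations have the form $U_1U_2U_3=1$, $U=s$ with $s\in S^{\pm1}$, or $U=1$. In a solution by reduced words, each equation of the first kind gives factorizations $U_i=P_iP_{i+1}^{-1}$ without cancellation (indices modulo $3$). We regard the $P_i$ as further unknowns, and replace the equation by these three.

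Fix such a solution extending $\tilde x$. A \emph{model} assigns to each unknown a word in $S^{\pm1}$ and some set of parameters and their inverses, and to each parameter a non-empty word in $S^{\pm1}$. We require that all the equations hold letter for letter, and that substitution returns the fixed solution letter for letter. The solution is a model of itself. Choose a model in which the unknowns have least total length, and let $W$ be the words assigned to the coordinates of $\tilde x$. Then (1) and (2) hold.

Each equation $U=PP'^{-1}$ determines a \emph{cut} in the word assigned to $U$, between $P$ and $P'^{-1}$. We claim that if $f$ is a subword of one of the unknowns with at least two letters, then some occurrence of $f$ or $f^{-1}$ has a cut in its interior.

Suppose not. In every unknown, mark the gap after the first letter of each occurrence of $f$, and the gap before the last letter of each occurrence of $f^{-1}$. No cut is marked, and the markings on the two sides of each equation agree. Join letters across marked gaps to form blocks. Replace each block with two or more letters by a new parameter depending only on the block as a word, with inverse blocks receiving inverse symbols. This is possible because a block represents a non-empty reduced word, and so differs from its inverse. The result is a shorter model, which proves the claim.

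If there are $q$ cuts, it follows that the unknowns have at most $2q(k-1)$ distinct subwords of length $k\ge2$. Every letter used is either a whole unknown or part of a subword of length two. This bounds the number of parameters and gives (3).
\end{proof}

From now on $\lambda$, $r_0$ and $B$ are chosen to work for all the $E_i$. The next proposition shows that $D$ is covered by a summable collection of families with only light parameters.

\begin{proposition}\label{prop:reduce}
If $m=\infty$ then $N_D(T)\le e^{O((\log T)^2)}$. If $m<\infty$ then there are a constant $C_1$ and a set $\W$ of families lying in $D$ such that the following hold.
\begin{enumerate}
\item Each $w\in\W$ has $k(w)\le\min(d,r_0)$ parameters, all of them light.
\item Each $x\in D$ can be written $x=w(u)$, with $w\in\W$ and
\[
mL(u)+\|w\|\le L(x)+C_1.
\]
If this $w$ is reducible, then also $x=w'(u')$, where $w'$ comes from $w$ by one merge, $u'\in\Gamma^{k(w)-1}$ and $mL(u')\le L(x)+C_1$.
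\item $\sum_{w\in\W}e^{-h\|w\|/m}<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x\in E_i\setminus E_i'$ and take the lift $\tilde x$ given by Theorem \ref{thm:RS}. Fix $K>\lambda^2$, so that no $\lambda$-quasi-geodesic with $K$ or more letters represents the identity.

By a \emph{decomposition} of $x$ we mean a tuple $W$ of words in $S^{\pm1}$ and the parameters, values $v_j\in\Gamma$, and a division of $\tilde x$ into consecutive pieces, one for each letter of $W$, subject to three conditions:
\begin{itemize}
\item the piece corresponding to $s\in S^{\pm1}$ is $s$;
\item a piece corresponding to $z_j^{\pm1}$ represents $v_j^{\pm1}$ and has at least $K$ letters;
\item $W(u)\in E_i$ for all $u$.
\end{itemize}
We obtain one from Lemma \ref{lem:model} by replacing each parameter whose word has fewer than $K$ letters by that word. The number of subwords of $W$ of length $k$ remains $O(k)$, uniformly in $x$.

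In any decomposition, $W(v)=x\notin E_i'$, so $W$ lies in $D$. Moreover, $W$ has no subword $\tau c\tau^{-1}$ with $c$ a word in $S^{\pm1}$ representing the identity, since the corresponding subword of $\tilde x$ would represent the identity. Hence the weight of a parameter is the number of times it appears in the words $W$. Both statements remain true, for the same reasons, if some parameters are replaced by their values.

In particular, every parameter which appears has weight at least $m$. If $m=\infty$, then $W=\tilde x$, and the first assertion follows from Lemma \ref{lem:LZ}.

Suppose $m<\infty$. If $W$ is reducible, merge two parameters. That is, replace the $m$ subwords representing $(\tau c\tau')^{\pm1}$ by $\tau^{\pm1}$, join the corresponding pieces of $\tilde x$, and give $\tau$ the value $v_\tau c(v)v_{\tau'}$. This is again a decomposition, and it has at most $mk$ new subwords of length $k$. Weights may change, so we reclassify the parameters and repeat. After at most $r_0$ steps we reach an irreducible $W$ which still has $O(k)$ subwords of length $k$. It has at most $\min(d,r_0)$ light parameters.

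Let $w$ be obtained from $W$ by replacing the heavy parameters with their values and renumbering the light ones. Let $u$ be the tuple of values of the light parameters, and let $\W$ consist of all $w$ arising in this way. Then (1) holds. Cutting $\tilde x$ at the ends of the at most $mr_0$ light pieces and applying \eqref{eq:morse} gives (2). The same argument applies after a further merge.

For (3), we count the $w\in\W$ with $\|w\|\le t$. Each is determined by $W$ and the values of the heavy parameters. The coefficients of $w$ are represented by quasi-geodesic subwords of $\tilde x$, so $W$ has $O(1+t)$ letters. By Lemma \ref{lem:LZ} there are $e^{o(t)}$ possibilities for $W$.

Choose $K'$ so that $(m+1)(s-2C_0)\ge(m+\frac12)s$ for $s>K'$. Cut the subwords representing the coefficients at both ends of every piece belonging to a heavy parameter with $|v_j|>K'$. Each such parameter appears at least $m+1$ times, so \eqref{eq:morse} gives
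\[
\bigl(m+\tfrac12\bigr)\sum_{j\text{ heavy},\ |v_j|>K'}|v_j|\le\|w\|\le t.
\]
By \eqref{eq:V}, there are at most $e^{ht/(m+1/2)+o(t)}$ possibilities for the heavy values. This proves (3).
\end{proof}

Summing \eqref{eq:V} over $\W$ gives the upper bound
\begin{equation}\label{eq:upper}
N_D(T)=O\bigl(T^{\min(d,r_0)-1}e^{hT/m}\bigr).
\end{equation}
We deduce a zero-one law, which is a counting version of Merzlyakov's theorem \cite{Me}.

\begin{corollary}\label{cor:01}
Every proper Diophantine subset of $\Gamma^n$ is thin. Consequently, for a family $w\in\Gamma_r^n$ with $r\ge1$, the set $\{u\colon w(u)\in D\}$ has thin complement if $w$ lies in $D$, and is thin otherwise.
\end{corollary}

\begin{proof}
Consider $m$ and $d$ for a proper Diophantine set $E\subset\Gamma^n$. If $m\ge2$, then $E$ is thin by Proposition \ref{prop:reduce} and \eqref{eq:upper}. If $m=1$, an irreducible family has at most one light parameter in each coordinate. If it had one in every coordinate, its image would be $\Gamma^n$. Hence $d\le n-1$, and \eqref{eq:upper} again shows that $E$ is thin. For the second statement, apply the first to the preimages of the $E_i$ and $E_i'$.
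\end{proof}

Thus $m$ and $d$ do not depend on the way $D$ was written. Their definitions do not involve $X$.

\section{Generic Substitutions}

To count the values of a family we need to rule out cancellation and accidental repetitions.

\begin{definition}
A tuple $u\in\Gamma^r$ is \emph{$(R,\rho)$-separated} if $(au_\tau|u_{\tau'})\le\rho$ whenever $a\in\Gamma$, $|a|\le R$ and $(a,\tau)\ne(1,\tau')$. It is \emph{$T$-generic} if $|u_j|\ge2T^{2/3}$ for all $j$ and, whenever $g\in\Gamma$ and $(g,i)\ne(1,j)$, no subsegment of $[o,u_jo]$ of length $T^{1/2}$ lies within distance $T^{1/4}$ of $g[o,u_io]$.
\end{definition}

\begin{lemma}\label{lem:generic}
Fix $r$, $R$ and $\rho$, and let $T\to\infty$ with $t\asymp T$. Among the $u\in\Gamma^r$ with $L(u)\le t$, the proportion which are not $T$-generic is $o(1)$. The proportion which are not $(R,\rho)$-separated is at most $C(1+\rho)e^{-h\rho}+o(1)$, where $C$ does not depend on $\rho$.
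\end{lemma}

\begin{proof}
By \eqref{eq:V}, the proportion with some $|u_j|<2T^{2/3}$ is $O(T^{-1/3})$, and we discard these tuples.

Put $l=T^{1/2}$ and $\eta=T^{1/4}$. Suppose that a subsegment $\sigma\subset[o,u_jo]$ of length $l$ lies within $\eta$ of $g[o,u_io]$, with $(g,i)\ne(1,j)$. Up to errors $O(\eta)$, $g^{-1}$ maps $\sigma$ isometrically into $[o,u_io]$. There are two cases.

Suppose first that $i\ne j$, or that this map reverses direction, or that it shifts by more than $l/4$. Then it matches two non-overlapping subsegments of length $l/4-O(\eta)$. Cut at their endpoints. One of the resulting factors is determined by another, up to $e^{O(\eta)}$ choices. So there are at most $e^{O(\eta)}V_{r+3}(t-l/4+O(\eta))=o(V_r(t))$ such $u$.

Otherwise $i=j$, $g\ne1$, and $g$ moves the ends of $\sigma$ by at most $l/4+O(\eta)$. Choose $p,q\in\Gamma$ with $po$ and $qo$ within a bounded distance of these ends. Then $p^{-1}q$ conjugates $p^{-1}gp$ to $q^{-1}gq$, and both of these have length at most $l/4+O(\eta)$. By \eqref{eq:cent} there are at most $e^{hl/2+O(\eta)}$ possibilities for $p^{-1}q$. There are at most $V_{r+1}(t-l+O(1))$ for the remaining factors, and the product is again $o(V_r(t))$.

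Now fix $(a,\tau)\ne(1,\tau')$ with $|a|\le R$, and suppose $(au_\tau|u_{\tau'})>\rho$. Choose $k\in\Gamma$ with $ko$ close to the point of $[o,u_{\tau'}o]$ at distance $\rho$ from $o$. By hyperbolicity, $a^{-1}ko$ is within $O(1)$ of the point of $[o,u_\tau o]$ at distance $\rho$ from $o$, where the constant depends on $R$ but not on $\rho$.

If $\tau\ne\tau'$, remove the initial factor $k$ from $u_{\tau'}$ and the initial factor $a^{-1}k$ from $u_\tau$. (When $\tau'=\tau^{-1}$ these are the two ends of one long element.) This reduces $L(u)$ by $2\rho-O(1)$, so there are $O(e^{h\rho}V_r(t-2\rho+O(1)))$ such $u$. If $\tau=\tau'$, then $a\ne1$ and $|k^{-1}ak|=O(1)$. By \eqref{eq:cent} there are $O(1+\rho)$ choices of $k$, and hence $O((1+\rho)V_r(t-\rho+O(1)))$ such $u$. Summing over $a,\tau,\tau'$ completes the proof.
\end{proof}

If $x=w(u)$, the normal form of $w_i$ describes a broken path from $o$ to $x_io$. An appearance $\alpha$ of $z_j^{\pm1}$ contributes a side $g_\alpha[o,u_jo]$. Here $g_\alpha$ is the value of the part of $w_i$ preceding $\alpha$, multiplied on the right by $u_j^{-1}$ if the exponent is $-1$.

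\begin{lemma}\label{lem:straight}
Let $w$ have weights $m_j$ and coefficients of length at most $R$, and fix $\rho$. There is $C$ such that the following holds for every $(R,\rho)$-separated $u$ with all $|u_j|\ge C$. We have
\[
\Bigl|L(w(u))-\sum_jm_j|u_j|\Bigr|\le C.
\]
Furthermore, $[o,w_i(u)o]$ contains non-overlapping subsegments $I_\alpha$, one for each appearance $\alpha$ in $w_i$ and in the same order, which cover all of it but length $C$. Each $I_\alpha$ is within Hausdorff distance $C$ of $g_\alpha[o,u_jo]$.
\end{lemma}

\begin{proof}
In the normal form \eqref{eq:nf} we have $(c_i,\tau_{i+1})\ne(1,\tau_i^{-1})$, so $(c_iu_{\tau_{i+1}}|u_{\tau_i}^{-1})\le\rho$. Thus the broken path consists of long sides, joined by short ones, with bounded Gromov products between consecutive long sides. The conclusions are the usual local-to-global property of such paths in a hyperbolic space \cite[Chapter 5]{GH}.
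\end{proof}

The next lemma says that two irreducible families can share a generic value only for a formal reason.

\begin{lemma}\label{lem:align}
Let $w,w'\in\Gamma_k^n$ be irreducible families in which every parameter has weight $m$. Fix $R\ge2\max(\|w\|,\|w'\|)$ and $\rho$. There is a finite set $\Theta(w,w')$ of substitutions $\theta=(\theta_1,\dots,\theta_k)$ of the form
\[
\theta_i=a_iz_{j(i)}^{\pm1}b_i,\qquad a_i,b_i\in\Gamma,
\]
satisfying $w'(\theta)=w$, such that the following holds for large $T$. Suppose that $u$ and $u'$ are $(R,\rho)$-separated, that $u$ is $T$-generic, that all $|u_i'|\ge T^{2/3}$, and that $w(u)=w'(u')$. Then $u'=\theta(u)$ for exactly one $\theta\in\Theta(w,w')$.
\end{lemma}

\begin{proof}
Implied constants depend only on $w,w',R,\rho$ and the action. Lemma \ref{lem:straight} gives two systems of subsegments of the same $n$ geodesics: $I_\alpha$, with elements $g_\alpha$, for $w(u)$, and $I'_\beta$, with elements $g'_\beta$, for $w'(u')$.

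Fix $i$ and let $\beta_1,\dots,\beta_m$ be the appearances of $z_i^{\pm1}$ in $w'$. Each $I'_{\beta_l}$ is covered, up to bounded length, by boundedly many of the $I_\alpha$. Taking a common refinement, we find a subsegment $\sigma\subset[o,u_i'o]$ of length at least a constant times $T^{2/3}$, and appearances $\alpha_1,\dots,\alpha_m$ in $w$, with $\alpha_l$ in the same coordinate as $\beta_l$, such that $g'_{\beta_l}\sigma$ lies within $O(1)$ of $I_{\alpha_l}$. If $\alpha_l$ is an appearance of $z_{j_l}^{\pm1}$, then $\sigma$ lies within $O(1)$ of each of the segments
\[
(g'_{\beta_l})^{-1}g_{\alpha_l}[o,u_{j_l}o].
\]
As $u$ is $T$-generic, all the $j_l$ equal one index $j$, and there is a single $a\in\Gamma$ with
\begin{equation}\label{eq:frames}
g_{\alpha_l}=g'_{\beta_l}a,\qquad l=1,\dots,m.
\end{equation}
If two of the $\alpha_l$ coincided, two long non-overlapping segments $I'_{\beta_l}$ of one geodesic would be at bounded Hausdorff distance. So $\alpha_1,\dots,\alpha_m$ are all the appearances of $z_j^{\pm1}$ in $w$.

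The segments $J=[o,u_jo]$ and $J'=a^{-1}[o,u_i'o]$ have a long overlap. For each $l$, the element $g_{\alpha_l}$ carries them to within $O(1)$ of $I_{\alpha_l}$ and $I'_{\beta_l}$. We claim that their endpoints agree up to $O(1)$.

Suppose that $J'$ contains a point $p$ at distance $A$ beyond the end $u_jo$ of $J$, where $A$ is a large constant. For every $l$, the point $g_{\alpha_l}p$ lies near the corresponding geodesic, at distance $A+O(1)$ beyond the end of $I_{\alpha_l}$. Hence each of the $m$ occurrences of $z_j$ has a continuation $(c_l,\tau_l)$, and $u_j^{-1}p$ lies within $O(1)$ of $c_l[o,u_{\tau_l}o]$. It follows that
\[
(c_{l'}^{-1}c_lu_{\tau_l}\,|\,u_{\tau_{l'}})\ge A-O(1)>\rho\quad\text{for all }l,l'.
\]
Since $u$ is separated, the continuations are all equal, which contradicts the irreducibility of $w$. The same argument applies at the other end of $J$. Exchanging the roles of $(w,u)$ and $(w',u')$ in this argument shows that $J$ does not extend far beyond $J'$ either. This proves the claim.

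If $J$ and $J'$ have the same direction, write $u_i'=a_iu_jb_i$ with $a_i=a$. Otherwise write $u_i'=a_iu_j^{-1}b_i$ with $a_i=au_j$. In both cases $|a_i|$ and $|b_i|$ are $O(1)$. Doing this for every $i$ defines $\theta$ with $u'=\theta(u)$.

The segments $I_\alpha$ and $I'_\beta$ are now matched in pairs, so $i\mapsto j(i)$ is a permutation and each coordinate of $w'(\theta)$ has the same sequence of symbols as that of $w$. By \eqref{eq:frames}, the two families also have the same elements $g_\alpha$ when evaluated at $u$. These elements, together with $u$ and $w(u)$, determine the coefficients. Hence $w'(\theta)=w$. We let $\Theta(w,w')$ consist of all substitutions with this property whose $a_i,b_i$ obey the bound just found.

Finally, if $au_\tau b=a'u_{\tau'}b'$ with $a,b,a',b'$ bounded, then $a[o,u_\tau o]$ and $a'[o,u_{\tau'}o]$ have endpoints within $O(1)$ of each other. Since $u$ is $T$-generic, this forces $\tau=\tau'$ and $a=a'$, and so $b=b'$. Thus $\theta$ is unique.
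\end{proof}

\begin{proposition}\label{prop:lower}
If an irreducible family with $k\ge1$ light parameters lies in $D$, then $N_D(T)\ge cT^{k-1}e^{hT/m}$ for some $c>0$ and all large $T$.
\end{proposition}

\begin{proof}
Let $W\in\Gamma_r^n$ be the family, with image contained in $E_i$ but not in $E_i'$. We first remove the heavy parameters. By Lemmas \ref{lem:generic} and \ref{lem:straight}, a non-trivial element of $\Gamma_r$ is not killed by every substitution. By Corollary \ref{cor:01}, the substitutions which kill it form a thin set. So do those for which $W$ takes a value in $E_i'$.

We can therefore find a substitution for which the value of $W$ is not in $E_i'$, and which is injective on the finite subset of $\Lambda$ formed by $1$, the coefficients of $W$ and their inverses. Using it for the heavy parameters alone gives an irreducible family $w$ lying in $D$, with $k$ parameters, all light.

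Take $R=2\|w\|$ and $\rho$ large. By Lemma \ref{lem:generic} and Corollary \ref{cor:01}, for large $T$ at least half of the $u$ with $mL(u)+\|w\|\le T$ are $(R,\rho)$-separated and $T$-generic and have $w(u)\in D$. They satisfy $L(w(u))\le T$. By Lemma \ref{lem:align}, the map $u\mapsto w(u)$ is at most $\#\Theta(w,w)$-to-one on them. Now apply \eqref{eq:V}.
\end{proof}

Comparing this with \eqref{eq:upper} shows that $d\le r_0$ and that $N_D(T)\asymp T^{d-1}e^{hT/m}$ when $m<\infty$. Together with Proposition \ref{prop:reduce}, this proves the first part of Theorem \ref{thm:main}.

For $D$ as in Corollary \ref{cor:half} and $1\ne g\in D$, the family $z_1gz_1^{-1}$ lies in $D$, so $m\le2$. A family with a parameter of weight one has image $\Gamma$, so $m=2$.

\section{The Asymptotic Formula}

Suppose that $m<\infty$ and write $Q(T)=T^{d-1}e^{hT/m}$. We first reduce to finitely many families.

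\begin{lemma}\label{lem:finite}
For each $\epsilon>0$ there is a finite set $\W_0$ of irreducible families lying in $D$, each with exactly $d$ parameters, all light, such that the following holds for large $T$. All but at most $\epsilon Q(T)$ of the $x\in D$ with $L(x)\le T$ have the form $w(u)$, with $w\in\W_0$ and $mL(u)\le T+C_1$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:reduce}(2) and \eqref{eq:V}, each $w\in\W$ accounts for $O(e^{-h\|w\|/m}Q(T))$ elements, uniformly in $w$. By part (3) of that proposition, we may discard all but finitely many $w$ at a cost of $\epsilon Q(T)/2$. A remaining $w$ with $k(w)<d$ accounts for $o(Q(T))$ elements. So does a reducible one, by the second statement in part (2). We let $\W_0$ consist of the others.
\end{proof}

Now assume (H). An element of $D$ may be represented in several ways by the families in $\W_0$, and we correct for this by dividing by a multiplicity.

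Fix $\epsilon$ and $\W_0$, and take $R\ge2\|w\|$ for all $w\in\W_0$. By Lemma \ref{lem:generic}, we can choose $\rho$ so that, for large $T$, at most $\epsilon Q(T)$ pairs $(w,u)$ with $w\in\W_0$ and $mL(u)\le T+C_1$ have $u$ not $(R,\rho)$-separated. Separation is a bound on finitely many Gromov products, so it makes sense for points of $\overline X^{2d}$. Choose a continuous $\chi\colon\overline X^{2d}\to[0,1]$ which equals $1$ on $(R,\rho)$-separated points and is supported on $(R,\rho+1)$-separated points. We write $\chi(u)$ for $\chi(\xi(u))$.

Let $\mathcal U_T$ be the set of $u\in\Gamma^d$ with all $|u_j|\ge T^{2/3}$, and define
\[
M(x)=\sum_{w\in\W_0}\ \sum_{u\in\mathcal U_T,\ w(u)=x}\chi(u),\qquad
\Sigma(T)=\sum_{x\in\Gamma^n,\ L(x)\le T}\min(1,M(x)).
\]
By Lemma \ref{lem:straight}, every pair $(w,u)$ contributing to $\Sigma(T)$ has $mL(u)\le T+O(1)$. By Corollary \ref{cor:01}, the $x\notin D$ therefore contribute $o(Q(T))$. On the other hand, Lemmas \ref{lem:finite} and \ref{lem:generic} and the choice of $\rho$ show that $M(x)\ge1$ for all but $(2\epsilon+o(1))Q(T)$ of the $x\in D$ with $L(x)\le T$. Hence
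\begin{equation}\label{eq:compare}
|N_D(T)-\Sigma(T)|\le3\epsilon Q(T)\quad\text{for large }T.
\end{equation}

\begin{proposition}\label{prop:limit}
The ratio $\Sigma(T)/Q(T)$ converges as $T\to\infty$.
\end{proposition}

\begin{proof}
Since $\min(1,M)=M/\max(1,M)$, we have
\begin{equation}\label{eq:Sigma}
\Sigma(T)=\sum_{w\in\W_0}\ \sum_{u\in\mathcal U_T,\ L(w(u))\le T}\frac{\chi(u)}{\max(1,M(w(u)))}.
\end{equation}
Each term is at most $1$, so the $u$ which are not $T$-generic contribute $o(Q(T))$. If $u$ is $T$-generic and $\chi(u)>0$, then Lemma \ref{lem:align}, applied with $\rho+1$, gives
\[
M(w(u))=\sum_{w'\in\W_0}\ \sum_{\theta\in\Theta(w,w')}\chi(\theta(u)).
\]
The entries of $\theta(u)$ and their inverses have the form $au_\tau b$, with $a$ and $b$ fixed. As $|u_\tau|\to\infty$, the points $au_\tau bo$ and $au_\tau o$ approach each other in $\overline X$. Thus there is a continuous function $f_w\ge0$, vanishing where $\chi$ does, such that the term in \eqref{eq:Sigma} is $f_w(\xi(u))+o(1)$, uniformly in $u$.

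Next we consider the lengths. Let $\chi(u)>0$ and suppose that $\xi(u)$ converges to $(\xi_\tau)\in(\partial X)^{2d}$. For a coordinate \eqref{eq:nf} of $w$, put $p_0=1$ and $p_{i+1}=p_ic_iu_{\tau_{i+1}}$. Then
\[
|p_{i+1}|-|p_i|-|u_{\tau_{i+1}}|=|c_i|-2(c_i^{-1}|u_{\tau_{i+1}})-2(p_i^{-1}|c_iu_{\tau_{i+1}}),
\]
and $|p_qc_q|-|p_q|=|c_q|-2(p_q^{-1}|c_q)$. By Lemma \ref{lem:straight}, $p_i^{-1}o\to\xi_{\tau_i^{-1}}$ for $i\ge1$. So the right-hand sides converge to continuous functions of $(\xi_\tau)$, which are finite by separation. By compactness, there is a continuous function $\Phi_w$, which we extend to all of $\overline X^{2d}$, such that
\begin{equation}\label{eq:Phi}
L(w(u))=mL(u)+\Phi_w(\xi(u))+o(1),
\end{equation}
uniformly for $u\in\mathcal U_T$ with $\chi(u)>0$.

For any $\delta>0$, the inner sum in \eqref{eq:Sigma} therefore lies, up to $o(Q(T))$, between the two sums of $f_w(\xi(u))$ over the sets $mL(u)+\Phi_w(\xi(u))\le T\pm\delta$. Applying Lemma \ref{lem:equi} and letting $\delta\to0$, we obtain
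\[
\lim_{T\to\infty}\frac{\Sigma(T)}{Q(T)}=m^{1-d}\sum_{w\in\W_0}\int f_we^{-h\Phi_w/m}\,d\nu_d.\qedhere
\]
\end{proof}

By \eqref{eq:compare}, the upper and lower limits of $N_D(T)/Q(T)$ differ by at most $6\epsilon$. Since $\epsilon$ is arbitrary, the ratio converges, and the limit is positive by Proposition \ref{prop:lower}. This finishes the proof of Theorem \ref{thm:main}.

\section{Closed geodesics}

In this section we assume (H), and $D\subset\Gamma$ is constructible and invariant under conjugation. We will count closed geodesics by counting the elements of $D$ whose axes pass near $o$.

Call a family \eqref{eq:nf} \emph{cyclically reduced} if $q=0$ or $(c_qc_0,\tau_1)\ne(1,\tau_q^{-1})$. Merging preserves this property. Define $m^\circ$ and $d^\circ$ exactly as $m$ and $d$ were defined, but allowing only cyclically reduced families. For the rest of the paper we write $m=m^\circ$, $d=d^\circ$ and $Q(T)=T^{d-1}e^{hT/m}$.

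For $x\ne1$, the product $(x|x^{-1})$ differs by $O(1)$ from the distance between $o$ and the axis $A_x$ of $x$. For $\kappa>0$ put
\[
D_\kappa=\{x\in D\colon(x|x^{-1})\le\kappa\}.
\]
On $D_\kappa$ we have $|x|=\ell(x)+O(1)$, and a conjugacy class of length at most $T$ has $O(1+T)$ elements in $D_\kappa$. If $\kappa$ is large, every class in $D$ meets $D_\kappa$.

\begin{lemma}\label{lem:cyclic}
Proposition \ref{prop:reduce} holds for $D_\kappa$, with cyclically reduced families and with $r_0$ independent of $\kappa$. The lower bound of Proposition \ref{prop:lower} holds for $D_\kappa$ if the family is cyclically reduced and $\kappa$ is large enough. Consequently, if $m<\infty$ then $d<\infty$ and Lemma \ref{lem:finite} holds for $D_\kappa$, with cyclically reduced families.
\end{lemma}

\begin{proof}
In the proof of Proposition \ref{prop:reduce}, take $K$ large in terms of $\kappa$. It is enough to check that the family given by a decomposition of $x\in D_\kappa$ is cyclically reduced, also after some parameters are replaced by their values. If it were not, $\tilde x$ would divide into subwords representing $p$, $y$ and $p^{-1}$, the first having at least $K$ letters. Then $|x|\ge2|p|+|y|-2C_0$ by \eqref{eq:morse}, while $|x^2|\le2|p|+2|y|$. Hence
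\[
(x|x^{-1})=|x|-\tfrac12|x^2|\ge|p|-2C_0>\kappa,
\]
a contradiction.

In the proof of Proposition \ref{prop:lower}, the substitution is injective on the coefficients and their inverses, so the family $w$ is again cyclically reduced. Applying Lemma \ref{lem:straight} to $w$ and to $w^2$ bounds $(w(u)|w(u)^{-1})$ for the $u$ used there. The last assertion follows as before.
\end{proof}

If $m=\infty$, this gives the first alternative of Theorem \ref{thm:closed}. Suppose that $m<\infty$. The lower bound in Lemma \ref{lem:cyclic} shows that
\begin{equation}\label{eq:pilower}
\pi_D(T)\ge cQ(T)/T
\end{equation}
for some $c>0$ and all large $T$.

Choose a continuous, compactly supported $\psi\colon X\to[0,1]$ whose $\Gamma$-translates sum to $1$. For $x\ne1$, let $p(x)$ be the largest $p\le m$ such that $x$ is a $p$th power, and put
\[
\phi(x)=p(x)\int_{A_x}\psi\,ds,\qquad\phi(1)=0.
\]
The function $\phi$ is bounded, and its restriction to $D$ is supported in some $D_\kappa$. If $x$ is the $p$th power of a generator of its centralizer, then the sum of $\phi$ over the conjugacy class of $x$ is $p(x)\ell(x)/p$. This equals $\ell(x)$ when $p\le m$, and is at most $\ell(x)$ otherwise. There are $O(Te^{hT/(m+1)})$ classes of length at most $T$ with $p>m$. Hence, summing on the left over the non-trivial classes in $D$,
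\begin{equation}\label{eq:P}
P(T):=\sum_{\ell(\mathfrak C)\le T}\ell(\mathfrak C)=\sum_{x\in D,\ \ell(x)\le T}\phi(x)+o(Q(T)).
\end{equation}

We treat the last sum as in section 5. Take $\W_0$ from Lemma \ref{lem:cyclic}, define $\chi$ and $M$ as before, and put
\[
\Sigma^\circ(T)=\sum_{\ell(x)\le T}\phi(x)\min(1,M(x)).
\]
As $\phi$ is bounded, and $|x|=\ell(x)+O(1)$ on its support, the argument for \eqref{eq:compare} shows that $\Sigma^\circ(T)$ differs from the sum in \eqref{eq:P} by $O(\epsilon Q(T))$. The implied constant does not depend on $\epsilon$.

To repeat the proof of Proposition \ref{prop:limit}, we need to control $\ell(w(u))$ and $\phi(w(u))$. Let $x=w(u)$ with $w\in\W_0$ and $\chi(u)>0$, and suppose that $\xi(u)\to(\xi_\tau)\in(\partial X)^{2d}$. Then
\[
xo\to\zeta^+=c_0\xi_{\tau_1},\qquad x^{-1}o\to\zeta^-=c_q^{-1}\xi_{\tau_q^{-1}}.
\]
These points are distinct, because $w$ is cyclically reduced and $(\xi_\tau)$ is separated. So the fixed points $x^\pm$ of $x$ converge to $\zeta^\pm$, and $\int_{A_x}\psi\,ds$ converges to the integral of $\psi$ over the geodesic joining them. That integral is continuous in $(\xi_\tau)$.

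The identity $\ell(x)=|x|-2(x^{-1}o|x^+)$ shows that \eqref{eq:Phi} holds for $\ell(w(u))$, with $\Phi_w$ replaced by $\Phi_w-2(\zeta^-|\zeta^+)$. Finally, the $p$th powers form a Diophantine set, so Corollary \ref{cor:01} shows that $p(w(u))$ is constant outside a thin set of $u$. The proof of Proposition \ref{prop:limit} now applies, and $\Sigma^\circ(T)/Q(T)$ converges. Letting $\epsilon\to0$, we find that $P(T)/Q(T)$ converges to some $C\ge0$.

The classes of length at most $T-\sqrt T$ number $O(P(T-\sqrt T))=o(Q(T)/T)$, and all the other classes counted by $\pi_D(T)$ have length $(1+o(1))T$. Therefore
\[
\pi_D(T)=(C+o(1))\,Q(T)/T=(C+o(1))\,T^{d^\circ-2}e^{hT/m^\circ}.
\]
By \eqref{eq:pilower} we have $C>0$, which proves Theorem \ref{thm:closed}.

\end{document}
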